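\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Om}{\Omega}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Gaussian free field in interlacing particle systems\\ at arbitrary times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the moments of the height fluctuations of the random surface growth model with a reflecting wall converge to those of the Gaussian free field at arbitrary space-time points on distinct characteristics. This was known at equal times and along space-like paths. The proof also covers the model without a wall, where it settles a conjecture of Borodin and Ferrari. Both results follow from a general theorem whose assumptions concern only the fixed-time distributions.
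\end{abstract}

\section{Introduction}
We study the growth model with a reflecting wall of \cite{BK} together with the model without a wall of \cite{BF}.

\textbf{Particle system.} Level $m\geq1$ carries particles $y^m_1>y^m_2>\cdots$, with $y^m_k\equiv m+1\pmod 2$ and $y^{m+1}_{k+1}<y^m_k<y^{m+1}_k$. At time zero, $y^m_k=m-2k+1$. Every particle has independent Poisson clocks of rates $\gamma_+$ and $\gamma_-$, at which it attempts a step of $+2$ and $-2$ respectively. An attempt is cancelled if it would break the interlacing with the level below. Otherwise it is carried out, and particles on higher levels are pushed one step in the same direction whenever interlacing requires it. The two systems are the following.
\begin{itemize}
\item \emph{With a wall.} Level $m$ has $\lceil m/2\rceil$ particles, all $y^m_k\geq0$, and $\gamma_\pm=1/2$. A particle at $0$ whose left clock rings attempts a step to the right.
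\item \emph{Without a wall.} Level $m$ has $m$ particles, $\gamma_+=1$ and $\gamma_-=0$.
\end{itemize}
We use the horizontal coordinate $x=(y+m-1)/2\in\Z$. For $p=(x,m)$, the height $h(p,t)$ is the number of particles on level $m$ with coordinate at least $x$ at time $t$. Put $H=h-\E h$.

\smallskip
\textbf{Limit shape.} For $\varkappa=(\xi,\eta)$ let
\[
S(\varkappa;z)=\gamma_+z+\gamma_-z^{-1}+\eta\log(z-1)-\xi\log z .
\]
Let $\mathbb U$ be the upper half-plane $\mathbb H$ if there is no wall, and $\{z\in\mathbb H:|z|>1\}$ if there is one. The \emph{liquid region} $\D$ consists of those $\varkappa$ for which $S$ has a critical point $\Om(\varkappa)\in\mathbb U$. This point is unique, and $\Om:\D\to\mathbb U$ is a diffeomorphism. At a large time $t$ the surface is curved in $t\D$, and its slope at $t\varkappa$ is determined by $\Om(\varkappa)$ \cite{BF,BK}. The rays $\{(t\varkappa,t):t>0\}$ are thus the \emph{characteristics}.

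\smallskip
\textbf{Gaussian free field fluctuations.} The Dirichlet Green's function of $\mathbb U$ is
\[
\mathcal G(z,w)=\frac1{2\pi}\log\left|\frac{Y(z)-\overline{Y(w)}}{Y(z)-Y(w)}\right|,
\]
where $Y(z)=z$ without the wall and $Y(z)=z+z^{-1}$ with it.

\begin{theorem}\label{Main}
Consider either system. For $1\leq j\leq k$ let $\varkappa_j\in\D$ and $\tau_j>0$ be arbitrary. Set $\Om_j=\Om(\varkappa_j)$ and $t_j=\tau_jN$, and let $p_j=t_j\varkappa_j+O(1)$ be lattice points. If the $\Om_j$ are distinct, then
\begin{equation}\label{Wick}
\lim_{N\to\infty}\pi^{k/2}\,\E\prod_{j=1}^kH(p_j,t_j)=\sum_{\sigma}\prod_{\{i,j\}\in\sigma}\mathcal G(\Om_i,\Om_j),
\end{equation}
where $\sigma$ runs over the pairings of $\{1,\dots,k\}$. In particular the limit is zero for odd $k$.

If instead $\Om_1=\Om_2$, then $\E[H(p_1,t_1)H(p_2,t_2)]\geq c\log N$ for some $c>0$ and all large $N$.
\end{theorem}

For $\tau_1=\dots=\tau_k$, formula \eqref{Wick} is Theorem 1.1 of Kuan \cite{Kuan} with the wall,\footnote{We use the normalization given by Theorem 2.3 of \cite{Kuan}; in particular, $H$ is not divided by $N$. Numbering in \cite{Kuan} and \cite{BF} refers to the arXiv versions.} and is contained in Theorem 1.3 of Borodin and Ferrari \cite{BF} without it. We use these equal-time results as input. The theorem of \cite{BF} holds along \emph{space-like paths}, on which the level does not increase as time increases. Zhou \cite{Zhou} treated space-like paths for the model with a wall. Conjecture 1.4 of \cite{BF} asserts that the space-like assumption can be dropped when the $\Om_j$ are distinct, and Theorem \ref{Main} proves this conjecture.

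Time-like covariances have been computed for related processes. These are the non-commutative random walks of \cite{Kuan2,Zhou}, which are identified with the particle systems along space-like paths, and the Gaussian degenerations of \cite{BCF,BCT}. We do not determine the constant in front of $\log N$ on a common characteristic.

\smallskip
\textbf{Idea of proof and generalization.} No determinantal formula is known off space-like paths, so we work with the generator. The result is a general statement.

\begin{theorem}\label{Informal}
Suppose that the fixed-time distributions of a dynamics of the above type are determinantal Gibbs measures, with a kernel satisfying certain bounds (Definition \ref{Regular}). Then the moments in \eqref{Wick} depend on $\tau_1,\dots,\tau_k$ only through an error $O(N^{-c})$.
\end{theorem}

The precise version is Theorem \ref{General}. The growth rate at a site is a nonlinear function of the tiling. We show that it can be replaced by its linearization, which transports fluctuations along characteristics. Such a replacement is called a Boltzmann--Gibbs principle, after \cite{BR}. Here it requires control of the inverse Kasteleyn matrix of a box with a random, rough boundary. We obtain this by bounding the \emph{expected} absolute value of that matrix by a monomer correlation, which decays polynomially. To pass from smooth averages to heights at single points, we use the monotonicity of the dynamics.

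Several ingredients are taken from earlier work. Lemma \ref{Bilinear} is the recursion of Chhita and Ferrari \cite{CF}. Lemma \ref{Tower} uses the tower moves of Luby, Randall and Sinclair \cite{LRS}. The decay in Lemma \ref{Monomer} adapts Schultz's argument for impenetrable bosons \cite{Sch}. Dominating a function by an increasing one, as in Lemma \ref{Influence}, goes back to Newman \cite{New}.

\smallskip
\textbf{Outline of paper.} Section \ref{Statement} states the assumptions and the general theorem. Sections \ref{Algebra} and \ref{Analysis} prove it, given two fixed-time estimates. Section \ref{Specific} checks the assumptions for both systems and deduces Theorem \ref{Main}. Section \ref{Lemmas} proves the two estimates.

\section{General Results}
\subsection{Statement of the Main Theorem}\label{Statement}
View $\Z^2$ as a triangular lattice with edge directions $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$. Indices are taken modulo $3$, and $f_i=(e_{i+1}-e_{i+2})/3$. We name each triangle by its center. The triangles around $p$ are the black ones $p-f_i$ and the white ones $p+f_i$. We write $b\sim w$ if $b-w\in\{f_1,f_2,f_3\}$, and call such a pair a \emph{dimer}. By interlacing,
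\[
n_i(p):=\one_{i=2}+h(p)-h(p+e_i)\in\{0,1\}.
\]
This is the indicator of the dimer $(p-f_{i+1},p+f_{i+2})$, of \emph{type} $i$, in a perfect matching of the triangles. A particle at $p$ is the dimer of type $1$ formed by $b_p=p-f_2$ and $w_p=p+f_3$.

For $z\in\mathbb H$, $p=(x,m)$ and $p'=(x',m')$, let
\begin{equation}\label{gz}
g_z(b_p,w_{p'})=\frac1{2\pi i}\int_{\bar z}^{z}(u-1)^{m-m'}(-u)^{x'-x}\,\frac{du}{u}.
\end{equation}
The path crosses $(0,\infty)$ if $m\geq m'$ and $(-\infty,0)$ otherwise. This is the kernel of a translation invariant Gibbs measure $\pi_z$ on matchings (see \cite{KOS} and \cite[Section 2.3]{CF}). Put
\[
\zeta=(z-1,\,-z,\,1),\qquad a_i=|\zeta_i/\zeta_1|,\qquad d_z(p)=|z-1|^m|z|^{-x}.
\]
For a kernel $F$, write $\hat F(b_p,w_{p'})=F(b_p,w_{p'})\,d_z(p')/d_z(p)$. On a dimer of type $i$ we have $F=a_i\hat F$.

Now consider the dynamics of the introduction, with or without the wall, with any rates $\gamma_\pm\geq0$ and any deterministic initial configuration. Let $\D$ be an open subset of $\{\eta>0\}$, contained in $\{\xi>\eta/2\}$ if there is a wall. Let $\Om:\D\to\mathbb H$ be smooth.

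\begin{definition}\label{Regular}
The process is \emph{regular} if every point of $\D$ is the center of a disc $D\subset\D$ on which the following hold for large $t$.
\begin{enumerate}
\item[(1)] $S'(\varkappa;\Om(\varkappa))=0$ for $\varkappa\in D$.
\item[(2)] Given the heights at time $t$ outside a box in $tD$, those inside are uniformly distributed among the admissible ones.
\item[(3)] There is a kernel $G$ such that distinct dimers $(b_1,w_1),\dots,(b_k,w_k)$ in $tD$ are all present at time $t$ with probability $\det[G(b_i,w_j)]$, and
\begin{equation}\label{Dirac}
\sum_{b\sim w'}G(b,w)=\one_{w=w'},\qquad \sum_{w\sim b'}G(b,w)=\one_{b=b'}.
\end{equation}
\item[(4)] There is a positive function $d$ on $tD$ such that
\[
|G(b_p,w_{p'})|\leq \frac{C}{1+|p-p'|}\,\frac{d(p)}{d(p')}.
\]
If $p,p'$ are within $t^{1/4}$ of $o\in tD$ and $z=\Om(o/t)$, then
\[
\hat G(b_p,w_{p'})=\hat g_z(b_p,w_{p'})+O(t^{-1/2}),\qquad \frac{d(p)}{d(p')}\asymp\frac{d_z(p)}{d_z(p')}.
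\]
\item[(5)] For every $k$ there are $p_1(t),\dots,p_k(t)\in tD$ such that $\E\prod_jH(p_j(t),t)$ is bounded in $t$.
\end{enumerate}
\end{definition}

\begin{remark}
Conditions (2) and (3) say that the tiling is locally a dimer model with inverse Kasteleyn matrix $G$. Condition (4) comes from steepest descent, and asks only for an upper bound at large distances. Condition (5) controls the additive constant in the height, which the dimers in $tD$ do not see.
\end{remark}

For $\psi\in C_c^\infty(\D)$ let $H_t(\psi)=t^{-2}\sum_p\psi(p/t)H(p,t)$.

\begin{theorem}\label{General}
Suppose that the process is regular, and let $\varkappa_j,t_j,p_j$ be as in Theorem \ref{Main}. The following hold for some $c>0$ as $N\to\infty$.
\begin{enumerate}
\item[(a)] $\E\big(H_{t_1}(\psi)-H_{t_2}(\psi)\big)^2=O(N^{-c})$ for $\psi\in C_c^\infty(\D)$.
\item[(b)] If the $\varkappa_j$ are distinct, there are $\psi_j\in C_c^\infty(\D)$, depending only on $\varkappa_1,\dots,\varkappa_k$, such that
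\[
\E\prod_{j}H(p_j,t_j)=\E\prod_{j}H_N(\psi_j)+O(N^{-c}).
\]
\item[(c)] If $\varkappa_1=\varkappa_2$, then $\E[H(p_1,t_1)H(p_2,t_2)]\geq c\log N$.
\end{enumerate}
\end{theorem}

We use the following conventions. All times are comparable to $N$, and points $p$ considered at time $t$ have $p/t$ in a fixed compact subset of $\D$. By a partition of unity, a test function may be assumed to be supported well inside one disc $D$. The first $CN$ levels form a Markov chain $h_t$ with bounded jump rates, and $L$ is its generator.

A quantity is \emph{negligible} if it is $O(N^{-K})$ for all $K$. We write $X\lesssim X'$ if for every $\epsilon>0$ we have $X\leq N^\epsilon X'$ up to a negligible term. Positive constants $c,C$ may change from line to line. We fix $r=\lceil\log^2N\rceil$, and $B(p,R)$ denotes a ball.

\subsection{Algebraic steps in proof of Theorem \ref{General}}\label{Algebra}
Fix a direction $e_i$. The six triangles around $q$ form a hexagon. We call $q\pm f_i$ its \emph{tips}. The other four triangles form the dimers $n_i(q)$ and $n_i(q-e_i)$, which we call \emph{rungs}. They are shared with the hexagons at $q+e_i$ and $q-e_i$ respectively. Define
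\[
\mu_i^+(q)=\prod_{k\neq i}n_k(q-e_k),\quad \mu_i^-(q)=\prod_{k\neq i}n_k(q),\quad
j_i^\pm(q)=\sum_{s=1}^r\prod_{l=0}^{s-1}\mu_i^\pm(q\pm le_i).
\]
Thus $\mu_i^\pm(q)=1$ means that both tips are matched to the ends of the rung between $q$ and $q\pm e_i$. By Proposition \ref{Moments}(a) below, a run of $r/2$ consecutive empty rungs has negligible probability. So truncating the sum at $r$ is harmless.

A \emph{flip} at $q$ changes $h(q)$ alone by $\pm1$. Let $h^q$ be $h$ raised by one at $q$. The \emph{influence} of $q$ on a function $Z$ of $h_t$ is
\[
I_Z(q)=\E\big[\,|Z(h_t^q)-Z(h_t)|\,;\ h_t^q\text{ is admissible}\big],\qquad I_Z(K)=\sum_{q\in K}I_Z(q).
\]

\begin{lemma}\label{Generator}
Outside an event of negligible probability,
\[
Lh(q)=\gamma_+j_3^+(q)-\gamma_-j_2^-(q),
\]
and each possible transition that changes $h(q)$ is a succession of at most $r$ flips along a line. Copies of the process started from ordered height functions can be coupled to stay ordered. Increasing functions of $h_t$ are nonnegatively correlated.
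\end{lemma}
\begin{proof}
There is a particle at $q-e_1$ which is not blocked on the right exactly when $\mu_3^+(q)=1$. Its step raises $h(q)$. It is moved by its own clock, and by every clock whose ring raises $h(q+e_3)$. This gives $j_3^+$, and left steps give $j_2^-$ in the same way. A push can be performed one particle at a time, starting from the top. Longer pushes, including those starting at the boundary, require a long run of empty rungs.

Realize the reflection by a separate clock, which acts only on a particle at $y=0$. Every update is then built from maxima and minima of shifted coordinates, so it preserves order. It follows that $h_t$ is increasing in the clocks that move particles right and decreasing in the others. Harris's inequality gives the last claim.
\end{proof}

Let $\mathcal R_s(q)$ be the event that $n_3(q-e_3)=1$ and $\mu_3^+(q+le_3)=1$ for $0\leq l<s$. On this event we can raise $q,q+e_3,\dots,q+(s-1)e_3$ by successive flips. Call the result $h^{q,s}$, and set
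\[
\nu_Z(q)=\sum_{s=1}^r\E\big[Z(h_t^{q,s})-Z(h_t);\ \mathcal R_s(q)\big].
\]
Flips preserve probabilities, by condition (2). Hence
\begin{equation}\label{nuI}
|\nu_Z(q)|\leq r\,I_Z(B(q,2r)),\qquad\text{and}\qquad \nu_Z(q)\geq I_Z(q)\ \text{ if $Z$ is increasing.}
\end{equation}
Write $\nabla_iF(q)=F(q+e_i)-F(q)$.

\begin{lemma}\label{Tower}
If $|Z|\leq N^C$, then up to a negligible error,
\[
\Cov\big(Z,\ j_3^+(q-e_3)-j_3^+(q)+\nabla_1\nabla_2h(q)\big)=\nu_Z(q).
\]
\end{lemma}
\begin{proof}
Drop the index $3$ from $j,\mu,n,e$. If the rung $n(q-e)$ is empty, each of its ends is matched to a tip of $q$ or of $q-e$. Therefore, barring a long run of empty rungs,
\begin{align*}
j^+(q-e)&=\mu^+(q-e)+(1-n(q-e))\,j^+(q),\\
\mu^+(q-e)-\mu^-(q)&=1-n_1(q)-n_2(q)-n(q-e)=-\nabla_1\nabla_2h(q).
\end{align*}
The second argument of the covariance thus equals $\mu^-(q)-n(q-e)j^+(q)$. We have $n(q-e)j^+(q)=\sum_s\one_{\mathcal R_s(q)}$.

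The map $h\mapsto h^{q,s}$ is a measure preserving bijection from $\mathcal R_s(q)$ onto the event that $\mu^-(q+le)=1$ for $0\leq l<s$ and $n(q+(s-1)e)=1$. Since $\mu^-(q)=\mu^-(q)\big(n(q)+\mu^-(q+e)\big)$, the indicators of these events sum to $\mu^-(q)$. The claim follows.
\end{proof}

Introduce commuting symbols $[bw]$, for all black $b$ and white $w$, subject to $[bw][b'w']=-[bw'][b'w]$. A product with a repeated triangle then vanishes. Given a kernel $G$ satisfying \eqref{Dirac}, define a linear functional by
\[
\big\langle[b_1w_1]\cdots[b_kw_k]\big\rangle=\det[G(b_i,w_j)].
\]
We identify the indicator of a dimer with its symbol. On products of distinct dimers, $\langle\cdot\rangle$ is then the expectation. Let $B_i(q)=-[bw]$, where $b,w$ are the tips $q-f_i$, $q+f_i$.

\begin{lemma}\label{Bilinear}
Let $M=\prod_{l=0}^{r-1}\mu_i^\pm(q\pm le_i)$. Let $R=\prod(1-n)$, the product being over the $r$ rungs between $q$ and $q\pm re_i$. Then
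\[
B_i(q)-j_i^\pm(q)\equiv M\,B_i(q\pm re_i)\equiv R\,B_i(q\pm re_i).
\]
Here $\equiv$ means equality inside $\langle\cdot\rangle$ after multiplication by any expression not involving the ends of these rungs.
\end{lemma}
\begin{proof}
Let $b,w$ be the tips of $q$, let $b',w'$ be the tips of $q\pm e_i$, and let $(b_0,w_0)$ be the rung between them. If $X$ does not involve $w_0$, then \eqref{Dirac} and a row expansion give $X\equiv X([bw_0]+[b_0w_0]+[b'w_0])$. The same holds at $b_0$. With $\mu=[bw_0][b_0w]=\mu_i^\pm(q)$, these two rules give
\[
-[bw]\equiv\mu+[bw_0][b'w]\equiv\mu+[bw_0][b'w][b_0w']=\mu-\mu\,[b'w'].
\]
Iterating proves the first identity. If every monomial of $X$ contains $b'$ and $w'$, the same rules give $(1-[b_0w_0])X\equiv\mu X$. Applied from the far end, this turns $R$ into $M$.
\end{proof}

We now linearize. Define $V_i=(V_{i1},V_{i2})\in\R^2$ by
\begin{equation}\label{Vi}
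V_{i1}\zeta_1+V_{i2}\zeta_2=-\zeta_1\zeta_2\zeta_3/\zeta_i^2 .
\end{equation}
With $V_i$ evaluated at $z=\Om(q/t)$, put
\[
u_i^\pm(q)=j_i^\pm(q)-V_{i1}n_1(q)-V_{i2}n_2(q).
\]
Condition (1) reads $\xi\zeta_1+\eta\zeta_2=\gamma_+z(z-1)-\gamma_-(z-1)/z$ at $z=\Om(\varkappa)$. This says that
\begin{equation}\label{Velocity}
\gamma_+V_3-\gamma_-V_2=\varkappa .
\end{equation}
Also $V_3=(|z|^2,|z-1|^2)$. Writing $\partial_i$ for the derivative along $e_i$, define on $\D$
\[
\cL\phi=\dv(V_3\,\partial_3\phi)+\partial_1\partial_2\phi .
\]
Its second order part is $-(\Om\partial_1+(\Om-1)\partial_2)(\bar\Om\partial_1+(\bar\Om-1)\partial_2)$, with frozen coefficients. So $\cL$ is an elliptic operator in divergence form, with the sign of $-\Delta$ and no zeroth order term.

\subsection{Analysis steps in proof of Theorem \ref{General}}\label{Analysis}
The next two propositions concern a single time. They are proved in Section \ref{Lemmas}.

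\begin{proposition}\label{Moments}
(a) A given run of $\lfloor r/2\rfloor$ consecutive rungs is empty with negligible probability.

(b) If $X$ is $n_i$ or $j_i^\pm$, and $\theta$ is supported in $tD$, then for every $k$,
\[
\Big\|\sum_q\theta(q)\big(X(q)-\E X(q)\big)\Big\|_k\lesssim\|\theta\|_2 .
\]

(c) $\|H(p,t)\|_k\lesssim1$ for every $k$.
\end{proposition}

Call a function $Z$ of $h_t$ \emph{tame} if $|Z|\leq N^C$ and $\|Z\|_2\lesssim1$.

\begin{proposition}[Boltzmann--Gibbs principle]\label{BG}
There are $A\geq1$ and $c\in(0,1)$ with the following property. Let $Z$ be tame, let $\ell=\lfloor N^\delta\rfloor$ with $\delta\in(0,1/12]$ fixed, and let $\ell\leq\rho\leq CN$. Suppose that $\theta$ is supported well inside $tD$ and that, for some $p\in tD$,
\[
|\theta(q)|\lesssim(\rho+|q-p|)^{-1},\qquad|\nabla\theta(q)|\lesssim(\rho+|q-p|)^{-2}.
\]
If $K$ is the $C\ell$-neighborhood of the support of $\theta$, then
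\begin{equation}\label{BG1}
\Big|\Cov\Big(Z,\sum_q\theta(q)u_i^\pm(q)\Big)\Big|\lesssim\ell^A\rho^{-1}I_Z(K)+\ell^{-c}.
\end{equation}
Moreover,
\begin{equation}\label{BG2}
|\Cov(Z,n_i(q))|\lesssim\ell^AI_Z(B(q,C\ell))+\ell^{-c}.
\end{equation}
\end{proposition}

A \emph{linear observable} at time $s$ is a variable $X=\sum_p\theta(p)H(p,s)$ with $\|\theta\|_1\leq C$. It is \emph{located} in a set if that set contains $p/s$ whenever $\theta(p)\neq0$. Replacing $\theta$ by $|\theta|$ gives an increasing observable $X^*$.

\begin{lemma}\label{Influence}
Let $K\subset\D$ be compact.

(a) If $Z$ is tame and increasing, then $I_Z(tK)\lesssim1$.

(b) Let $W=X_1\cdots X_k$ be a product of linear observables at times $\geq t$. Put $Z=\E[W|h_t]$ and $Z_a=\E[X_a^*|h_t]$. Then $Z$ is tame, $I_Z(q)\lesssim\sum_aI_{Z_a}(q)$, and $I_Z(tK)\lesssim1$.
\end{lemma}
\begin{proof}
(a) Sum Lemma \ref{Tower} against $\phi(q/t)$, where $\phi\geq0$ is a smooth bump function. Use $\nabla_1h=-n_1$ and sum by parts once. This expresses $\sum_q\phi(q/t)\nu_Z(q)$ as the covariance of $Z$ with sums of $j_3^+$ and $n_1$ whose weights are $O(1/N)$. By Proposition \ref{Moments}(b) it is $\lesssim1$. Now apply \eqref{nuI}.

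(b) Tameness follows from Proposition \ref{Moments}(c). Run the process from $h_t$ and from $h_t^q$ in the monotone coupling, and let $\Delta$ denote the difference between the two copies. Then $|\Delta X_a|\leq\Delta X_a^*$.

In both copies all $|X_a|\leq N^\epsilon$, outside an event of negligible probability. For the second copy this holds because the flip preserves probabilities. Outside that event, $|\Delta W|\leq N^{k\epsilon}\sum_a\Delta X_a^*$. Take expectations, and apply (a) to the increasing functions $Z_a$.
\end{proof}

The next proposition identifies the influence with an elliptic operator applied to the covariance.

\begin{proposition}\label{Elliptic}
Let $Z,\ell,\rho$ be as in Proposition \ref{BG}, and let $\phi$ be supported well inside $D$. Suppose that $\Gamma(q)=\phi(q/t)$ satisfies $|\partial^\alpha\Gamma(q)|\lesssim(\rho+|q-p|)^{-|\alpha|}$ for $|\alpha|\leq3$. If $K$ is the $C\ell$-neighborhood of the support of $\Gamma$, then
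\[
\Big|\E[Z\,H_t(\cL\phi)]-\sum_q\Gamma(q)\nu_Z(q)\Big|\lesssim\ell^A\rho^{-1}I_Z(K)+\ell^{-c}.
\]
\end{proposition}
\begin{proof}
By Lemma \ref{Tower}, up to a negligible error,
\[
\sum_q\Gamma\nu_Z=\Cov\Big(Z,\ \sum_q(\nabla_3\Gamma)\,j_3^++\sum_q\Gamma\,\nabla_1\nabla_2h\Big).
\]
Substitute $j_3^+=u_3^++V_{31}n_1+V_{32}n_2$, and bound the term containing $u_3^+$ by \eqref{BG1}. The rest is linear in $h$, since $n_k-\E n_k=-\nabla_kH$. Summation by parts and Taylor's formula turn it into $H_t(\cL\phi)$, plus a sum of the $H(q,t)$ with weights $\lesssim(\rho+|q-p|)^{-3}$. By Proposition \ref{Moments}(c), that sum contributes $\lesssim\rho^{-1}\leq\ell^{-1}$.
\end{proof}

\begin{proposition}\label{Transport}
Let $F_t=\prod_{a=1}^kH_t(\psi_a)$, with the $\psi_a$ supported in a fixed compact subset of $\D$. Let $t'\leq t''$, and let $W$ be a possibly empty product of linear observables at times $\geq t''$. Then
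\[
\E[WF_{t'}]-\E[WF_{t''}]=O\Big(N^{-c}\prod_a\|\psi_a\|_{C^2}\Big).
\]
\end{proposition}
\begin{proof}
Normalize $\|\psi_a\|_{C^2}=1$. The function $Z_t=\E[W|h_t]$ solves $(\partial_t+L)Z_t=0$. Hence
\[
\frac d{dt}\E[Z_tF_t]=\E[Z_t(\partial_t+L)F_t]+\E\sum_{h'}L(h_t,h')\,\Delta Z_t\,\Delta F_t ,
\]
where $\Delta$ is the change under the transition $h_t\to h'$.

We use Lemma \ref{Generator}. Outside an event of negligible probability, $\lesssim N^2$ transitions affect $F_t$. Each consists of at most $r$ flips and changes $H_t(\psi_a)$ by $\lesssim N^{-2}$. Splitting $\Delta Z_t$ into flips and using Lemma \ref{Influence}, we find that the last term is $\lesssim N^{-2}$. Likewise, $L$ obeys the Leibniz rule on $F_t$ up to an error $\lesssim N^{-2}$ in $L^2$.

It remains to bound $\E[Z(\partial_t+L)H_t(\psi_a)]$, where $Z=Z_t\prod_{b\neq a}H_t(\psi_b)$. Lemma \ref{Influence}(b) applies to this $Z$. The weight $\theta(q)=t^{-2}\psi_a(q/t)$ satisfies $\partial_t\theta+\dv(\theta\,q/t)=0$. So by \eqref{Velocity} and summation by parts, the linear part of $Lh$ cancels the time derivative of the weight. With bars denoting centering, we obtain, up to a negligible error,
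\[
(\partial_t+L)H_t(\psi_a)=\sum_q\theta(q)\big(\gamma_+\bar u_3^+(q)-\gamma_-\bar u_2^-(q)\big)+\sum_qO(N^{-4})H(q,t).
\]
The last sum is $\lesssim N^{-2}$ in $L^2$. Apply \eqref{BG1} to $N\theta$ with $\rho=N$. This gives
\[
\Big|\frac d{dt}\E[Z_tF_t]\Big|\lesssim N^{-1}\big(\ell^AN^{-1}+\ell^{-c}\big).
\]
Choose $\delta$ small, and integrate over a time interval of length $O(N)$.
\end{proof}

We deduce that an observable is hardly influenced by sites away from its own characteristics.

\begin{lemma}\label{Localization}
In Lemma \ref{Influence}(b), suppose that $X_1,\dots,X_k$ are located in a compact set disjoint from $K$. Then $I_Z(tK)=O(N^{-c})$.
\end{lemma}
\begin{proof}
By Lemma \ref{Influence}(b), it suffices to treat $Z=\E[X|h_t]$ for one increasing observable $X$, at a time $s\geq t$. Covering $K$ by small discs, we may choose $\phi\geq0$ which equals $1$ on $K$ and is supported in a disc $D$, away from the location of $X$.

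Apply in turn \eqref{nuI}, Proposition \ref{Elliptic} with $\rho=N$ and $\delta$ small, and Proposition \ref{Transport}:
\[
I_Z(tK)\leq\sum_q\phi(q/t)\nu_Z(q)=\E[XH_t(\cL\phi)]+O(N^{-c})=\E[XH_s(\cL\phi)]+O(N^{-c}).
\]
Finally apply Proposition \ref{Elliptic} at time $s$, to $X$ itself. Its influence vanishes near the support of $\phi(\cdot/s)$, so $\E[XH_s(\cL\phi)]=O(N^{-c})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{General}]
(a) Let $t_1\leq t_2$. By Proposition \ref{Transport}, both $\E H_{t_1}(\psi)^2$ and $\E[H_{t_1}(\psi)H_{t_2}(\psi)]$ equal $\E H_{t_2}(\psi)^2+O(N^{-c})$.

\smallskip
For (b) and (c) we need to compare a single height with a smooth average. Fix $\varkappa\in\D$ and a small disc centered there. Let $\phi_0$ be the Dirichlet Green's function of $\cL$ in this disc, with pole $\varkappa$. By standard elliptic theory it is positive, and near the pole it is comparable to $\log(1/|\cdot-\varkappa|)$. Its derivatives of order $j$ are bounded there by $C|\cdot-\varkappa|^{-j}\log(1/|\cdot-\varkappa|)$.

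Let $\phi=\vartheta(\phi_0)$, where $\vartheta$ is smooth and convex, vanishes near $0$, and has slope $1$ near $\infty$. Then $\phi\geq0$ has compact support, and
\[
\cL\phi=\delta_\varkappa-\psi,\qquad\psi\in C_c^\infty,\quad\psi\geq0,\quad\textstyle\int\psi=1,
\]
with $\psi$ vanishing near $\varkappa$.

Multiply $\phi$ by a smooth cutoff which vanishes within distance $\rho/t$ of $\varkappa$ and equals $1$ beyond distance $2\rho/t$. The product $\phi_\rho$ satisfies the assumptions of Proposition \ref{Elliptic}. We have
\[
H_t(\cL\phi_\rho)=\sum_q\theta(q)H(q,t)-H_t(\psi),
\]
where $\theta$ is supported in $B(t\varkappa,2\rho)$, has integral $1$, and satisfies $|\theta|\lesssim\rho^{-2}$ and $|\nabla\theta|\lesssim\rho^{-3}$. In particular $|\sum_q\theta(q)-1|\lesssim\rho^{-1}$.

Let $p=t\varkappa+O(1)$. On the support of $\theta$, the difference $H(p,t)-H(q,t)$ is a signed sum of $O(\rho)$ centered dimer indicators. Take $\rho=\ell^{c/2}$, with $c$ as in \eqref{BG2}. That estimate gives, for tame $Z$,
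\begin{equation}\label{Smoothing}
\big|\E\big[Z\big(H(p,t)-H_t(\psi)-H_t(\cL\phi_\rho)\big)\big]\big|\lesssim\ell^{A+1}I_Z(B(p,C\ell))+\rho^{-1}.
\end{equation}

\smallskip
(b) Construct $\psi_j$ in this way, using well separated discs around the $\varkappa_j$. Let $W$ be a product of linear observables at times $\geq t_j$, located in the discs other than the $j$th. Let $Z=\E[W|h_{t_j}]$. By Lemma \ref{Localization}, the total influence on $Z$ of a neighborhood of the $j$th disc, dilated by $t_j$, is $O(N^{-c_1})$ for some $c_1>0$.

Choose $\delta$ so small that $(A+1)\delta<c_1/2$. The right side of \eqref{Smoothing} is then $O(N^{-c})$. So is $\E[ZH_{t_j}(\cL\phi_\rho)]$, by \eqref{nuI} and Proposition \ref{Elliptic} with $\lfloor\rho\rfloor$ in place of $\ell$. Therefore
\begin{equation}\label{Replace}
\E[W\,H(p_j,t_j)]=\E[W\,H_{t_j}(\psi_j)]+O(N^{-c}).
\end{equation}

Order the times as $t_1\leq\dots\leq t_k$. By \eqref{Replace}, replace $H(p_1,t_1)$ with $H_{t_1}(\psi_1)$. By Proposition \ref{Transport}, move this factor to time $t_2$. All factors now have times $\geq t_2$, so we can replace $H(p_2,t_2)$ with $H_{t_2}(\psi_2)$. Move both smooth factors to time $t_3$, and continue. We arrive at $\E\prod_jH_{t_k}(\psi_j)$. One more application of Proposition \ref{Transport} changes $t_k$ to $N$.

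\smallskip
(c) Let $t=t_1\leq t_2$, $X=H(p_2,t_2)$ and $\ell=\lfloor N^{1/12}\rfloor$. Let $Q$ be a box of side $O(\ell)$, centered at $p_1$ and containing the ball in \eqref{Smoothing}. Let $Z$ be the conditional expectation of $X$ given the heights outside $Q$ at time $t$.

The uniform measure on height functions in $Q$ is monotone in its boundary values and satisfies the FKG inequality. Hence $Z$ is increasing, and $\E[XH(p_1,t)]\geq\E[ZH(p_1,t)]$. Also, $I_Z$ vanishes on $Q$. Use \eqref{Smoothing}, then Lemma \ref{Influence}(a) and Proposition \ref{Elliptic} with $\lfloor\rho^{1/(2A)}\rfloor$ in place of $\ell$. This gives
\[
\E[XH(p_1,t)]\geq\E[ZH_t(\psi)]+\sum_q\phi_\rho(q/t)\nu_Z(q)+o(1).
\]
The first term on the right is nonnegative by Lemma \ref{Generator}.

Let $\chi$ be a bump function of radius $N^{-\epsilon}$, equal to $1$ on $B(\varkappa_1,N^{-\epsilon}/2)$, where $\epsilon>0$ is small and fixed. Then $\phi\geq c\chi\log N$. Since $\nu_Z\geq0$, and $\nu_Z=0$ wherever $\phi_\rho\neq\phi$, it suffices to bound $\sum_q\chi(q/t)\nu_Z(q)$ from below.

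The function $(\cL\chi)(\cdot/t)$ vanishes on $Q$, and $\|\cL\chi\|_{C^2}=O(N^{4\epsilon})$. Propositions \ref{Elliptic} and \ref{Transport} therefore give
\begin{align*}
\sum_q\chi(q/t)\nu_Z(q)&=\E[XH_t(\cL\chi)]+o(1)=\E[XH_{t_2}(\cL\chi)]+o(1)\\
&=\sum_q\chi(q/t_2)\nu_X(q)+o(1).
\end{align*}
The last sum is at least the probability that $h(p_2,t_2)$ can be raised by a flip. By condition (4), this tends to the same probability under $\pi_{\Om(\varkappa_1)}$, which is positive.
\end{proof}

\section{Specific Results}\label{Specific}
\subsection{Particle systems with and without a wall}
We return to the two systems of the introduction, with $\D$ and $\Om$ as defined there.

\begin{theorem}\label{IsRegular}
Both systems are regular.
\end{theorem}

This implies Theorem \ref{Main}. Indeed, by Theorem \ref{General}(b), the moment in \eqref{Wick} differs by $O(N^{-c})$ from the equal-time moment with $\tau_1=\dots=\tau_k=1$. The limit of the latter is given by \cite[Theorem 1.1]{Kuan} and \cite[Theorem 1.3]{BF}. (The critical point used in \cite{BF} is $1-\bar\Om$, which leaves $\mathcal G$ unchanged.) The last assertion of Theorem \ref{Main} is Theorem \ref{General}(c).

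Condition (1) holds by definition. Solving it with the wall gives
\[
\xi-\frac\eta2=\frac{|\Om|-|\Om|^{-1}}2\Big(\cos\arg\Om+\frac{|\Om|+|\Om|^{-1}}2\Big)>0,\qquad\eta>0,
\]
and without the wall it gives $(\xi,\eta)=(|\Om|^2,|\Om-1|^2)$.

Condition (2) is the Gibbs property proved in \cite{BF,BK}. It says that, given one level, the levels below are uniformly distributed, apart from weights on the wall. Condition (5) follows from the equal-time theorems just quoted, with $N=t$. We check (3) and (4) in the next two sections.

\subsection{Algebraic steps in proof of Theorem \ref{IsRegular}}
For $p=(x,m)$ put
\[
\cE_p(z)=e^{t(\gamma_+z+\gamma_-/z)}(z-1)^m(-z)^{-x}.
\]
Let $\kappa(z,v)=1$ without the wall, and $\kappa(z,v)=(z-1)(v+1)/(zv-1)$ with it.

\begin{proposition}
Condition (3) holds with
\begin{multline}\label{Kernel}
G(b_{p_1},w_{p_2})=\frac1{(2\pi i)^2}\oint\frac{dz}z\oint\frac{\cE_{p_1}(z)}{\cE_{p_2}(v)}\,\frac{\kappa(z,v)\,dv}{z-v}\\
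-\frac{\one_{m_1<m_2}}{2\pi i}\oint\frac{\cE_{p_1}(z)}{\cE_{p_2}(z)}\frac{dz}z ,
\end{multline}
where $z$ runs over a large circle and $v$ over a small circle around $1$.
\end{proposition}
\begin{proof}
The relations \eqref{Dirac} follow from $\cE_p+\cE_{p-e_2}+\cE_{p+e_3}=0$ and the analogous identity for $1/\cE_p$. The indicator in \eqref{Kernel} produces their right sides.

Without the wall, \eqref{Kernel} is the kernel of \cite[Theorem 1.1]{BF}, after inverting both integration variables and conjugating by $(-1)^x$. The determinantal formula for dimers of all types is \cite[Theorem 5.1]{BF}.

With the wall, that formula is proved away from the wall in \cite[Propositions 2.5 and 3.2]{Kuan}, for a conjugate $\tilde K$ of the kernel of \cite[Theorem 4.1]{BK}. Let $E_p(z)=(1-z^{-1})\cE_p(z)$ and $\Xi(v)=E_{p_2}(v)^{-1}+E_{p_2}(1/v)^{-1}$. Write out the Jacobi polynomials in $\tilde K$ and use the symmetry $z\mapsto1/z$. This gives
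\[
\tilde K=\frac1{2\pi i}\oint_{|z|=1}\frac{dz}z\,E_{p_1}(z)\bigg[\frac1{2\pi i}\oint_{|v|=2}\frac{\Xi(v)(1-v^{-2})\,dv}{z+z^{-1}-v-v^{-1}}+\one_{m_1\geq m_2}\Xi(z)\bigg].
\]
Move $z$ to $|z|=3/2$, and substitute $v\mapsto1/v$ in the second half of $\Xi(v)$. The inner integral now runs over the boundary of the annulus $1/2<|v|<2$. It has poles at $1$, $z$ and $1/z$, and the last two contribute $-\Xi(z)$.

Finally, enlarge the $z$-contour. For $m_1<m_2$ the function $E_{p_1}(z)/E_{p_2}(1/z)$ vanishes at infinity, so its integral is zero. What remains is \eqref{Kernel}.
\end{proof}

\subsection{Analysis steps in proof of Theorem \ref{IsRegular}}
Let $d(p)=|\cE_p(\Om(p/t))|$. Since $\Om$ is a critical point, the gradient of $\log d$ is $(-\log|\Om|,\log|\Om-1|)$. This proves the comparison of $d$ with $d_z$ in condition (4).

Take $p_1,p_2\in tD$ with $D$ small, and write $\Om_j=\Om(p_j/t)$. Let $\beta(v)=|v-1|$ without the wall and $\beta(v)=|v-1|^2/|v|$ with it. We use the contours
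\[
\Gamma_1=\{|z|=|\Om_1|\},\qquad\Gamma_2=\partial\{v:\beta(v)<\beta(\Om_2)\}.
\]
The functions $|z|$ and $\beta(z)$ are coordinates on $\mathbb H$. So $\Gamma_1$ and $\Gamma_2$ meet, transversally, in exactly one conjugate pair $z_*,\bar z_*$, with $z_*$ near $\Om_1$ and $\Om_2$.

We claim that on $\Gamma_1$ and $\Gamma_2$ respectively,
\begin{equation}\label{Descent}
|\cE_{p_1}(z)|\leq d(p_1)e^{-ct\operatorname{dist}(z,\{\Om_1,\bar\Om_1\})^2},\quad
|\cE_{p_2}(v)|\geq d(p_2)e^{ct\operatorname{dist}(v,\{\Om_2,\bar\Om_2\})^2}.
\end{equation}
On $\Gamma_1$, with $s=\cos\arg z$, the function $\log|\cE_{p_1}|$ is an affine function of $s$ plus $\frac{m_1}2\log(1+|\Om_1|^2-2|\Om_1|s)$. This is strictly concave in $s$ and critical at $\Om_1$.

On $\Gamma_2$, write $\beta=\beta(\Om_2)$. Without the wall put $s=\cos\arg(v-1)$, and with the wall put $s=\cos\arg v$ and $\nu_j=x_j-m_j/2\geq ct$. Up to a constant, $\log|\cE_{p_2}|$ equals, respectively,
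\[
t\beta s-\tfrac{x_2}2\log(1+\beta^2+2\beta s)\qquad\text{or}\qquad\tfrac t2(\beta+2s)s-\nu_2\operatorname{arccosh}(\beta/2+s).
\]
The second formula holds for $|v|\geq1$. Both functions are strictly convex in $s$ and critical at $\Om_2$. With the wall, $\Gamma_2$ is invariant under $v\mapsto1/v$, and $|\cE_{p_2}(1/v)|=|v|^{2\nu_2}|\cE_{p_2}(v)|$. This handles $|v|<1$ and proves \eqref{Descent}.

In \eqref{Kernel}, expand the $v$-contour to $\Gamma_2$, which crosses no poles. Then shrink the $z$-contour to $\Gamma_1$. Three contributions result.

First, the residues at $z=v$ are integrated over the arc of $\Gamma_2$ outside $\Gamma_1$. Together with the single integral in \eqref{Kernel}, they give $g_{z_*}(b_{p_1},w_{p_2})$. By \eqref{Decay} below, its modulus is at most $C(1+|p_1-p_2|)^{-1}|\cE_{p_1}(z_*)/\cE_{p_2}(z_*)|$. By \eqref{Descent}, the last ratio is at most $d(p_1)/d(p_2)$.

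Second, with the wall there are residues at $z=1/v$. They involve $\cE_{p_1}(z)/\cE_{p_2}(1/z)$ on the same arc. Along this arc its modulus is proportional to $|z|^{-\nu_1-\nu_2}$, so it is largest at $z_*$. There it is at most $|z_*|^{-2\nu_2}d(p_1)/d(p_2)\leq e^{-ct}d(p_1)/d(p_2)$.

Third, there is the double integral over $\Gamma_1\times\Gamma_2$. Its singularities are integrable by transversality. Near $(z_*,z_*)$, use arclength coordinates $\mathbf s\in\R^2$ measured from that point. By \eqref{Descent}, this part is at most $d(p_1)/d(p_2)$ times
\[
C\int\frac{e^{-ct|\mathbf s-\mathbf s_0|^2}}{|\mathbf s|}\,d\mathbf s\leq\frac C{\sqrt t+t|\mathbf s_0|}.
\]
Here $|\mathbf s_0|\geq c|\Om_1-\Om_2|\geq c|p_1-p_2|/t$. The conjugate part is the same, and the rest of the integral is $O(1/t)\,d(p_1)/d(p_2)$.

Altogether,
\[
G(b_{p_1},w_{p_2})=g_{z_*}(b_{p_1},w_{p_2})+O\Big(\frac1{\sqrt t+|p_1-p_2|}\Big)\frac{d(p_1)}{d(p_2)},
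\]
which gives the first bound in (4). If $p_1,p_2$ are within $t^{1/4}$ of $o$ and $z=\Om(o/t)$, then $z_*=z+O(t^{-3/4})$. Moving the endpoints in \eqref{gz} from $z_*$ to $z$ costs $O(t^{-3/4})\,d_z(p_1)/d_z(p_2)$. This completes the proof of Theorem \ref{IsRegular}. \qed

\section{Asymptotic Lemmas}\label{Lemmas}
\subsection{Kernel estimates}
All estimates in this section are uniform for $z$ in compact subsets of $\mathbb H$. Write $b-w=\sum_ik_if_i$ with $\sum_ik_i=1$. Evaluating one integral by residues shows that \eqref{gz} is equivalent to
\[
\hat g_z(b,w)=\int_{|s_1|=|s_2|=|s_3|=1}\frac{s_1^{k_1}s_2^{k_2}s_3^{k_3}}{a_1s_1+a_2s_2+a_3s_3}\,ds ,
\]
where $ds$ is Haar measure. Thus $\hat g_z$ inverts the adjacency operator $\mathsf K$ with weights $a_i$. Rotating the lattice permutes the $\zeta_i$ cyclically.

Modulo a common phase, the denominator has two simple zeros, at $s_i=\zeta_i/|\zeta_i|$ and at the conjugate point. Let $U$ be a finite linear combination of translations in $b$ whose symbol vanishes at both zeros. A dyadic decomposition around the zeros gives
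\begin{equation}\label{Decay}
|\hat g_z(b,w)|\leq\frac C{1+|b-w|},\qquad|U\hat g_z(b,w)|\leq\frac C{(1+|b-w|)^2}.
\end{equation}
Along a line of rungs of type $i$, the matrix $a_i\hat g_z$ is, up to conjugation by signs, a discrete sine kernel of some density $\varrho_i\in(0,1)$. For $i=1$ this can be read off from \eqref{gz}, and the other cases follow by rotation.

For a kernel $\Phi$, let $\Phi[\cdot]$ be the linear map sending $[bw]$ to $\Phi(b,w)$.

\begin{lemma}\label{Cauchy}
Suppose that $\sum_{b\sim w'}\Phi(b,w)=\sum_{w\sim b'}\Phi(b,w)=0$ in $B(o,20\ell)$. Let $\mathsf m$ be the average of $|\hat\Phi|$ over pairs in this ball. Then $|\hat\Phi|\leq C\mathsf m$ in $B(o,4\ell)$.

Suppose further that $\chi$ is supported in $B(o,2\ell)$ with $|\nabla\chi|\leq C/\ell$, and that bounded real numbers $v_k$ satisfy $\sum_kv_k\zeta_k=-\zeta_1\zeta_2\zeta_3/\zeta_i^2$. Then
\[
\Big|\sum_q\chi(q)\,\Phi\Big[B_i(q)-\sum_kv_kn_k(q)\Big]\Big|\leq C\ell\,\mathsf m .
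\]
\end{lemma}
\begin{proof}
Let $\chi_0$ be a $C/\ell$-Lipschitz cutoff, equal to $1$ on $B(o,8\ell)$ and supported in $B(o,16\ell)$. For $F=\hat\Phi(\cdot,w)$ we have $\chi_0F=\hat g_z\mathsf K(\chi_0F)$. Since $\mathsf KF=0$, the function $\mathsf K(\chi_0F)$ is supported where $\chi_0$ varies, and is bounded by $C/\ell$ times neighboring values of $|F|$.

Use this representation in both variables, together with \eqref{Decay}. In $B(o,4\ell)$ we obtain $|\hat\Phi|\leq C\mathsf m$ and $|U\hat\Phi|\leq C\mathsf m/\ell$, for any $U$ as in \eqref{Decay}.

In the sum, shift $q$ in each term so that the white argument is always $w_q$. This changes $\chi$ by $O(1/\ell)$, at a total cost $O(\ell\mathsf m)$. What is left is $\sum_q\chi(q)\,U\hat\Phi$, evaluated near the diagonal, for a single operator $U$. Since $-2f_i=f_{i+1}+f_{i+2}-f_i$, the symbol of $U$ at the first zero is proportional to $\zeta_{i+1}\zeta_{i+2}/\zeta_i+\sum_kv_k\zeta_k=0$. The coefficients are real, so it also vanishes at the second. Hence this part is $O(\ell\mathsf m)$ too.
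\end{proof}

\begin{lemma}\label{Hadamard}
Let $q_1,\dots,q_k\in tD$ have mutual distances at least $10r$. Let each $X_a$ be some $n_i(q_a)$ or $j_i^\pm(q_a)$, and let $X_a'$ be $n_i(q_a)$ or $B_i(q_a)$ accordingly. Then $\E\prod_aX_a-\langle\prod_aX_a'\rangle$ is negligible.
\end{lemma}
\begin{proof}
By Lemma \ref{Bilinear}, the difference is a sum of boundedly many terms, each containing at least one factor $R$. Up to sign, such a term is a determinant indexed by $k$ symbols $[bw]$ and by between $1$ and $k$ runs of $r$ rungs. Its matrix is $G$, with $1$ subtracted on the diagonal at the rungs.

Conjugate the matrix, giving an index at position $q$ near $q_a$ the factor $d(q_a)d_z(q)/d_z(q_a)$, where $z=\Om(q_a/t)$. By condition (4), all entries are then bounded by $C/(1+\text{distance})$. So all rows have bounded norm. Within one run, the entries are those of the sine kernel minus the identity, up to $O(t^{-1/2})$.

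A full row of the sine kernel minus the identity has squared norm $1-\varrho_i$. Other runs add $O(1/r)$ to the squared norm of a row. Thus all but boundedly many rows have norm at most $1-c$. By Hadamard's inequality, the determinant is $O(e^{-cr})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Moments}]
(a) This is the last estimate, applied to a single run with no extra symbols.

(b) Split the lattice into $O(r^2)$ classes of $10r$-separated points. It suffices to treat one class. Let $T_q=\theta(q)(X(q)-\E X(q))$ and $T=\sum_qT_q$, and let $k$ be even.

For distinct points, Lemma \ref{Hadamard} expresses $\E\prod_aT_{q_a}$, up to a negligible error, as $\pm\prod_a\theta(q_a)$ times a determinant with zero diagonal. Consider the matrix with off-diagonal entries $|\theta(q)\theta(q')|^{1/2}/|q-q'|$ and zero diagonal. Its squared Hilbert--Schmidt norm is at most $C\log N\,\|\theta\|_2^2$. Expand the determinant over permutations and use condition (4). Each cycle is bounded by the trace of a power, at least the second, of this matrix. Hence
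\[
\Big|\sum_{q_1,\dots,q_k\text{ distinct}}\E\prod_aT_{q_a}\Big|\lesssim\|\theta\|_2^k .
\]
By Newton's identities, $T^k$ differs from the sum over distinct points by a polynomial in $T$ and the power sums $\sum_qT_q^l$, $l\geq2$. This polynomial has degree at most $k-2$ in $T$, and $|\sum_qT_q^l|\leq(r\|\theta\|_2)^l$. Therefore
\[
\|T\|_k^k\lesssim\sum_{l=0}^{k-2}\|T\|_k^l\,\|\theta\|_2^{k-l},
\]
which gives (b).

(c) Any $p,p'\in tD$ are joined by a unit flow in $tD$ of energy $O(\log N)$. Summing height increments against this flow, (b) gives $\|H(p,t)-H(p',t)\|_k\lesssim1$. In condition (5), write each factor as $H(p,t)$ plus such a difference. For even $k$, H\"older's inequality yields $\|H(p,t)\|_k^k\lesssim\sum_{l<k}\|H(p,t)\|_k^l$.
\end{proof}

\subsection{Monomer estimates}
Let $\Sigma$ be a finite set of triangles with equally many of each color, and let $\det\hat g_z(\Sigma)$ be the corresponding minor. For a set $\omega$ of disjoint dimers, let $a(\omega)$ be the product of their weights $a_i$. We also write $\omega$ for the set of triangles it covers. Two such sets are \emph{incompatible} if no matching contains both.

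\begin{lemma}\label{Monomer}
There is a function $\cZ\geq0$ with the following properties.
\begin{enumerate}
\item[(a)] $|\det\hat g_z(\Sigma)|\leq\cZ(\Sigma)\leq1$.
\item[(b)] $\sum_\omega a(\omega)\cZ(\Sigma\cup\omega)\leq\cZ(\Sigma)$, for any finite family of pairwise incompatible sets $\omega$ disjoint from $\Sigma$.
\item[(c)] The average of $\cZ(\{b,w\})$ over pairs in a ball of radius $\ell$ is $O(\ell^{-c})$.
\item[(d)] Let $\Sigma_s$ consist of the tips of $s+1$ consecutive hexagons in direction $e_1$, and the ends of the $s$ rungs between them. Then $(a_2a_3)^s\cZ(\Sigma_s)\leq Ce^{-cs}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Wrap each level into a cycle of length $J$. In a matching, the sites without particles form non-intersecting paths. They step from $(x,m)$ to $(x,m+1)$ with weight $a_3$, or to $(x+1,m+1)$ with weight $a_2$. We use the standard fermionic description of such paths, as in \cite{OR}.

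On the exterior algebra of $\C^J$, let $T=\lambda^{-1}\bigwedge(a_3+a_2\mathsf S)$. Here $\mathsf S$ is the cyclic shift, and
\[
\lambda=\prod_{s^J=1}\max(1,|a_3+a_2s|).
\]
Let $\Psi$ be the normalized wedge product of the Fourier modes with $|a_3+a_2s|>1$. These modes form an arc symmetric about $1$, so their number is odd. The coordinates of $\Psi$, in the basis indexed by subsets, are Vandermonde determinants with a common phase. We take them nonnegative. Note that $T\Psi=T^*\Psi=\Psi$.

Represent a triangle $w_{(x,m)}\in\Sigma$ by the creation operator at $x$, and $b_{(x,m)}\in\Sigma$ by the annihilation operator. Apply these operators in order of level, creation first within a level, with a factor $T$ between consecutive levels. By Wick's theorem, the expectation of the product in the state $\Psi$ is $\pm\det\hat g^J(\Sigma)$. Here $\hat g^J$ is a Riemann sum for \eqref{gz}, taken on $|u|=|z|$, and it tends to $\hat g_z$.

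Now discard all signs. Replace the creation and annihilation operators by their entrywise absolute values $\sigma_x^*,\sigma_x$. Replace $T$ by the matrix $\mathsf T$ of weights of non-intersecting steps, divided by $\lambda$. Call the resulting expectation $\cZ_J(\Sigma)$. It is the weighted count of matchings of a piece of the cylinder with $\Sigma$ removed, the two boundary levels being weighted by $\Psi$.

For an odd number of paths, $\mathsf T=T$. So $\cZ_J$ does not depend on how many levels are used. For an even number, $\mathsf T$ is given by the same formula with the antiperiodic shift. Let $\cZ$ be a pointwise limit of $\cZ_J$ along a subsequence.

Property (b) and the first inequality in (a) are clear from the interpretation as a count. Next, the function $\log^+|a_3+a_2e^{i\varphi}|$ has a derivative of bounded variation. Its sums over periodic and antiperiodic modes therefore differ by $O(1/J)$. As the shifts are normal, $\|\mathsf T\|\leq1+O(1/J)$. Since $\|\sigma_x\|=1$, we get $\cZ\leq1$.

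For (c), sum over $b$ and $w$ in intervals of length $O(\ell)$ on two fixed levels. By the Cauchy--Schwarz inequality and the bound on $\|\mathsf T\|$, it suffices to show that
\[
\lim_{J\to\infty}\langle\Psi,\sigma_0^*\sigma_k\Psi\rangle\leq Ck^{-c}\qquad(k\geq1).
\]
The operator $\sigma_0^*\sigma_k$ is the corresponding fermionic product multiplied by $(-1)^{\#}$, where $\#$ counts the paths strictly between $0$ and $k$. By Wick's theorem the limit equals
\[
\tfrac12\big|\det[\one_{x=y}-2P(x,y)]_{0\leq x<k,\ 0<y\leq k}\big|,
\]
where $P$ is the sine kernel of density $1-\varrho_1$. The operator $1-2P$ is unitary. So row $x\geq1$ has squared norm at most $1-4\sum_{l\geq x}P(0,l)^2\leq1-c/x$. Hadamard's inequality gives the bound $Ck^{-c}$.

For (d), put $\mathsf z_s=(a_2a_3)^s\cZ_J(\Sigma_s)$, and consider the next rung beyond one end of $\Sigma_s$. Its ends are matched either to the tips of the next hexagon or to each other. The first case contributes $\mathsf z_{s+1}$, and does not occur when $s=J-1$.

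In the second case, $\Sigma_s$ together with that rung can be covered by dimers of types $2$ and $3$, leaving $s+1$ consecutive rungs empty. This case thus contributes at most $C$ times the probability, in the state $\Psi$, that $s+1$ given sites all carry paths. By Hadamard's inequality for a positive semidefinite matrix, that probability is at most $e^{-cs}$. Hence $\mathsf z_s\leq\mathsf z_{s+1}+Ce^{-cs}$, and (d) follows by summation.
\end{proof}

From now on $\ell=\lfloor N^\delta\rfloor$ with $\delta\leq1/12$, $o\in tD$, and $z=\Om(o/t)$.

\begin{lemma}\label{TV}
The law of the dimers in $B(o,C\ell)$ at time $t$ is within $O(\ell^4N^{-1/2})$ of $\pi_z$ in total variation.
\end{lemma}
\begin{proof}
Let $\omega$ range over the possible sets of dimers meeting the ball. The two probabilities of $\omega$ are $a(\omega)|\det\hat G(\omega)|$ and $a(\omega)|\det\hat g_z(\omega)|$. Expand the first determinant in minors of $\hat G-\hat g_z$, whose entries are $O(N^{-1/2})$. This bounds the sum of the absolute differences by
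\[
\sum_{k\geq1}k!\,(CN^{-1/2})^k\sum_{\Sigma}\sum_{\omega\supset\Sigma}a(\omega)\,\cZ(\omega\setminus\Sigma).
\]
Here $\Sigma$ consists of $k$ black and $k$ white triangles, so there are at most $(C\ell^2)^{2k}/k!^2$ choices.

Given $\Sigma$, there are at most $3^{2k}$ choices for the set $\omega_1$ of dimers of $\omega$ that meet $\Sigma$. Given $\omega_1$, the possible sets of remaining dimers are pairwise incompatible. By Lemma \ref{Monomer}(a),(b), their sum is at most $a(\omega_1)\cZ(\omega_1\setminus\Sigma)\leq C^k$. The total is at most $\exp(C\ell^4N^{-1/2})-1$.
\end{proof}

\subsection{The Boltzmann--Gibbs principle}
Let $Q_o$ be the box of side $100\ell$ centered at $o$. Let $\Pi_o$ be the conditional expectation given the heights outside $Q_o$.

\begin{lemma}\label{Conditional}
Let $\chi$ be as in Lemma \ref{Cauchy}. Let $U=\sum_q\chi(q)u_i^\pm(q)$, with the coefficients $V_i$ frozen at $z$. Then
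\[
\|\Pi_oU-\E U\|_1\leq C\ell^{1-c},\qquad\|\Pi_on_i(o)-\E n_i(o)\|_1\leq C\ell^{-c}.
\]
\end{lemma}
\begin{proof}
Under both the law at time $t$ and $\pi_z$, the operator $\Pi_o$ is the uniform average inside $Q_o$. Since $|U|\leq Cr\ell^2$, Lemma \ref{TV} allows us to replace the law by $\pi_z$. After a rotation we may assume that $i=1$.

The conditional expectations depend only on the set $\omega$ of dimers meeting the triangles along the boundary of $Q_o$. By duality, it suffices to bound covariances with a centered function $X$ of $\omega$ satisfying $|X|\leq2$. Write $X=\sum_\omega X(\omega)\prod_{e\in\omega}[e]$. Using the kernel $g_z$, define
\[
\Phi(b,w)=\big\langle X\,[bw]\big\rangle,\qquad b,w\in B(o,21\ell).
\]
By \eqref{Dirac} and $\langle X\rangle=0$, the function $\Phi$ satisfies the equations of Lemma \ref{Cauchy}. By Lemma \ref{Monomer}(a),(b),
\[
|\hat\Phi(b,w)|\leq2\sum_\omega a(\omega)\,\cZ(\{b,w\}\cup\omega)\leq2\cZ(\{b,w\}).
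\]
Thus $\mathsf m=O(\ell^{-c})$, by Lemma \ref{Monomer}(c). Since $\Cov(X,n_k(q))=\Phi[n_k(q)]$, the second claim follows from Lemma \ref{Cauchy}.

By Lemma \ref{Bilinear},
\[
\Cov(X,j_1^\pm(q))=\Phi[B_1(q)]-\big\langle X\,M\,B_1(q\pm re_1)\big\rangle .
\]
By Lemma \ref{Monomer}(a),(b),(d), the last term is at most $C(a_2a_3)^r\cZ(\Sigma_r)$ in absolute value, which is negligible. The first claim now follows from Lemma \ref{Cauchy} and \eqref{Vi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{BG}]
We use the theorem of Randall and Tetali \cite{RT}, which builds on \cite{LRS}. It states that the flip chain on the lozenge tilings of a simply connected region has mixing time bounded by a fixed power of the area of the convex hull of the region.

Given the heights outside $Q_o$, the region left to be tiled is a union of simply connected pieces. So the spectral gap of the flip chain, and hence its conductance, is at least a fixed negative power of $\ell$. Applying the conductance bound to the level sets of $Z$, we obtain
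\begin{equation}\label{Poincare}
\E|Z-\Pi_oZ|\leq\ell^{A_0}I_Z(Q_o)
\end{equation}
for an absolute constant $A_0$.

For $n=n_i(o)$ we have
\[
\Cov(Z,n)=\E[(Z-\Pi_oZ)\,n]+\E[Z\,(\Pi_on-\E n)].
\]
Bound the first term by \eqref{Poincare}. Bound the second by the Cauchy--Schwarz inequality and Lemma \ref{Conditional}, using $|\Pi_on-\E n|\leq1$. This proves \eqref{BG2}.

For \eqref{BG1}, let $\chi_o$, $o\in\ell\Z^2$, be the piecewise bilinear partition of unity. Let $U_o$ be the centered version of $\sum_q\chi_o(q)\theta(q)u_i^\pm(q)$, with $V_i$ frozen at $o$. By Proposition \ref{Moments}(b), freezing changes $\sum_oU_o$ by $\lesssim\ell/N$ in $L^2$.

Put $\theta_o=(\rho+|o-p|)^{-1}$. Then $\sum_o\theta_o^2\lesssim\ell^{-2}$, and $|\nabla(\chi_o\theta)|\lesssim\theta_o/\ell$. Write
\[
\E\Big[Z\sum_oU_o\Big]=\sum_o\E[(Z-\Pi_oZ)\,U_o]+\E\Big[Z\sum_o\Pi_oU_o\Big].
\]
We have $|U_o|\lesssim\ell^2/\rho$, and the boxes have bounded overlap. By \eqref{Poincare}, the first sum is $\lesssim\ell^{A_0+2}\rho^{-1}I_Z(K)$. It remains to prove that $\|\sum_o\Pi_oU_o\|_2\lesssim\ell^{-c}$.

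Lemma \ref{Conditional} gives $\|\Pi_oU_o\|_1\lesssim\theta_o\ell^{1-c}$, and Proposition \ref{Moments}(b) gives $\|\Pi_oU_o\|_4\lesssim\theta_o\ell$. By interpolation, $\|\Pi_oU_o\|_2\lesssim\theta_o\ell^{1-c/3}$. So the pairs with $|o-o'|\leq200\ell$ contribute $\lesssim\ell^{-2c/3}$ to the second moment.

Suppose that $|o-o'|>200\ell$. Then $\Pi_{o'}U_{o'}$ is a function of the heights outside $Q_o$, and $U_o$ is a function of the heights outside $Q_{o'}$. Hence
\[
\E[\Pi_oU_o\cdot\Pi_{o'}U_{o'}]=\E[U_oU_{o'}].
\]
By Lemma \ref{Hadamard}, we may replace each $j_i^\pm$ on the right by $B_i$. For a fixed symbol $[b'w']$ near $o'$, the covariance with $[bw]$ is then
\[
\Phi(b,w)=-G(b,w')\,G(b',w).
\]
This function satisfies the equations of Lemma \ref{Cauchy} near $o$. By condition (4), $\mathsf m\leq C|o-o'|^{-2}$. Apply that lemma, and sum over the $O(\ell^2)$ symbols near $o'$:
\[
|\E[U_oU_{o'}]|\lesssim\theta_o\theta_{o'}\,\ell^3\,|o-o'|^{-2}.
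\]
These pairs contribute $\lesssim\ell\sum_o\theta_o^2\lesssim\ell^{-1}$ in total. This proves \eqref{BG1}.
\end{proof}

\end{document}
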